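\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cyl}{\mathcal{C}}
\newcommand{\ta}{\tilde a}
\newcommand{\tb}{\tilde b}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Non-uniqueness for Complex Conductivities]{Non-uniqueness in Calder\'on's Problem for Continuous Complex Conductivities in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Our subject is the recovery of the coefficient in the boundary value problem
\begin{equation}\label{dirichlet}
\left\{\begin{array}{ll}\dv\gamma\nabla u=0 & \text{in }\Omega,\\ u=f & \text{on }\partial\Omega.\end{array}\right.
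\end{equation}
Here $\gamma$ is a \emph{conductivity}, that is, a bounded measurable function $\gamma\colon\Omega\to\C$ whose real part is bounded below by a positive constant. Complex values arise whenever the applied current is alternating, the imaginary part being the frequency times the permittivity.

All functions will be complex-valued, and the product $\xi\cdot\eta=\xi_1\eta_1+\xi_2\eta_2$ is bilinear. By the Lax--Milgram Theorem, (\ref{dirichlet}) has a unique weak solution $u\in W^{1,2}(\Omega)$ for each $f\in H^{1/2}(\partial\Omega)$.

\begin{definition}
The Dirichlet-to-Neumann map $\Lambda_\gamma\colon H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is given by
\[
\langle\Lambda_\gamma f,\varphi|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla\varphi,\qquad\varphi\in W^{1,2}(\Omega),
\]
where $u$ solves (\ref{dirichlet}).
\end{definition}

Calder\'on \cite{C} asked whether $\Lambda_\gamma$ determines $\gamma$. For real conductivities in the plane it does, with no smoothness assumption \cite{AP}. We show that for complex conductivities it does not, even if they are continuous and nearly constant.

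\begin{theorem}\label{main}
Let $\gamma_*$ be a conductivity which is continuous on $\overline\Omega$, let $B\subset\Omega$ be an open disc and let $\varepsilon>0$. There are pairwise distinct conductivities $\gamma_s$, indexed by the points $s$ of a disc in $\C$, such that
\begin{enumerate}
\item[(i)] $\gamma_s$ is continuous on $\overline\Omega$ and $\sup|\gamma_s-\gamma_*|<\varepsilon$;
\item[(ii)] $\gamma_s=\gamma_*$ outside a compact subset of $B$;
\item[(iii)] $\Lambda_{\gamma_s}$ does not depend on $s$.
\end{enumerate}
\end{theorem}

One may take $\gamma_*\equiv1$, or any other real continuous conductivity. So the uniqueness theorem of \cite{AP} does not extend to any complex $L^\infty$-neighbourhood of such a conductivity. Taking $\gamma_*\equiv1+i$ gives examples with positive permittivity. The coefficients are scalar and non-degenerate, and the measurements are made on the whole boundary.

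For real $\gamma$ in the plane, uniqueness was proved by Nachman \cite{Na} in $W^{2,p}$, $p>1$, by Brown and Uhlmann \cite{BU} in $W^{1,p}$, $p>2$, and by Astala and P\"aiv\"arinta \cite{AP} in $L^\infty$. For complex $\gamma$, Francini \cite{F} treated $W^{2,\infty}$ coefficients with small imaginary part. Bukhgeim's method \cite{B} removed the smallness, and Lakshtanov, Tejero and Vainberg \cite{LTV} reached Lipschitz coefficients. As far as we know, the complex problem has remained open for both bounded and continuous coefficients. Theorem \ref{main} settles these two cases. It does not decide the H\"older continuous case.

Our starting point is the use of conjugate pairs by Kenig and Rule \cite{KR}, who solve the regularity and Neumann problems for coefficients $A(x)$ independent of $t$. They bring the matrix to a normal form by a change of variables which commutes with conjugation. In that form, following an observation of Escauriaza, the two first derivatives of a single function make up a conjugate pair. The estimates are then carried by $u_t$ and its conjugate, which remain regular however rough $A$ is in $x$. We run these devices backwards, with complex-valued coordinates: we write down two conjugate pairs and read off the coefficient from them. This yields a conductivity on an annulus with two solutions, one vanishing near the inner boundary and the other near the outer boundary. Taking conjugates relative to these two solutions deforms the conductivity and leaves all Cauchy data unchanged.

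Several other ideas are borrowed. The deformation is a twice-iterated Moutard transformation, whose algebra is classical (see \cite{AN}, and \cite{GN} for the conductivity equation). Making a solution vanish by passing it through higher and higher frequencies goes back to Pli\'s \cite{P} and Miller \cite{Mi}. Planar systems are treated in \cite{IVV}, and the phase modulation in Lemma \ref{shift} is adapted from Meshkov \cite{Me}. Daud\'e, Kamran and Nicoleau \cite{DKN} used Miller's example to obtain non-uniqueness for anisotropic problems with partial data in higher dimensions. Our passage from matrices to scalars is an iteration in the manner of Nash \cite{N}, based on the standard lamination formulae \cite{Mil}; for convex integration in isotropic equations see \cite{AFS}. The plan of building a matrix coefficient with finitely many exact solutions and then making it scalar is, as we recall it, that of a 2026 OpenAI preprint on non-uniqueness for real bounded conductivities in three dimensions. We have not been able to check that reference. None of these works is needed to follow the proofs.

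Section \ref{prelim} collects the facts about conjugate pairs. Section \ref{reduct} reduces Theorem \ref{main} to the existence of the two special solutions. These are constructed for a symmetric matrix coefficient in Section \ref{matrix} and for a scalar coefficient in Section \ref{scalar}. The appendix shows that Runge approximation also fails in our example. The letter $C$ stands for absolute constants, not always the same, and $|A|$ is the operator norm of a matrix.

\section{Preliminaries}\label{prelim}

We work on the cylinder $\cyl=\R\times(\R/2\pi\Z)$, with coordinates $(x,t)$ and $z=x+it$. Write $Dv=(v_t,-v_x)$. As in \cite{KR}, $(u,\tu)$ is a \emph{conjugate pair} for a matrix $A=(a_{ij})$ if
\begin{equation}\label{conj}
A\nabla u=D\tu .
\end{equation}
In that case $\dv A\nabla u=0$. Conversely, suppose that a divergence free field in $L^2_{\rm loc}(\{c_1<x<c_2\})$ vanishes on a smaller cylinder. Its flux through the circles $x=\text{constant}$ is then zero, so it equals $Dv$ for a unique $v\in W^{1,2}_{\rm loc}$ vanishing on the smaller cylinder.

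If $A$ is symmetric and $a_{11}\neq0$, set
\[
\widehat A=(\alpha,\beta,\delta)=\Big(\frac1{a_{11}},\frac{a_{12}}{a_{11}},\frac{\det A}{a_{11}}\Big).
\]
Every triple with $\alpha\ne0$ comes from exactly one such $A$, and $a_{22}/a_{11}=\alpha\delta+\beta^2$. Solving (\ref{conj}) for the $x$-derivatives turns it into
\begin{equation}\label{hat}
u_x=\alpha\tu_t-\beta u_t,\qquad \tu_x=-\beta\tu_t-\delta u_t .
\end{equation}

We collect two pairs into a map $W=(a,b,\ta,\tb)$ with values in $\C^4$, and equip $\C^4$ with the skew-symmetric bilinear form
\[
[w,w']=w_1w_4'-w_4w_1'-w_2w_3'+w_3w_2'.
\]
The notation $W=(f_1,g_1;f_2,g_2)$, with a semicolon, will mean that
\[
a=f_1+g_1,\quad\ta=-if_1+ig_1,\qquad b=f_2+g_2,\quad\tb=-if_2+ig_2 .
\]
If the $f_j$ are holomorphic and the $g_j$ antiholomorphic, these are conjugate pairs for the identity matrix $I$. The reflection $t\mapsto-t$, accompanied by a change of sign of the conjugates and of the off-diagonal entries of $A$, preserves (\ref{conj}) and interchanges the roles of the $f_j$ and the $g_j$.

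\begin{lemma}\label{recover}
Where $\nabla a$ and $\nabla b$ are linearly independent over $\C$, there is a unique matrix $A$ for which $(a,\ta)$ and $(b,\tb)$ are conjugate pairs. It is symmetric if and only if $[W_x,W_t]=0$, or equivalently
\begin{equation}\label{symm}
df_1\wedge df_2=dg_1\wedge dg_2 .
\end{equation}
\end{lemma}

\begin{proof}
Equation (\ref{conj}) prescribes $A$ on a basis, and
\[
\nabla a\cdot A\nabla b-\nabla b\cdot A\nabla a=\nabla a\cdot D\tb-\nabla b\cdot D\ta=[W_x,W_t].
\]
Multiplied by $dx\wedge dt$, this is $da\wedge d\tb-db\wedge d\ta=-2i(df_1\wedge df_2-dg_1\wedge dg_2)$.
\end{proof}

The next lemma gives two ways of producing symmetric matrices. They are complex versions of the change of variables and of the pair of first derivatives in \cite{KR}.

\begin{lemma}\label{recipes}
(i) Let $\Phi$ and $\Psi$ be smooth with independent gradients, and define $A$ by $A\nabla\Phi=-iD\Phi$ and $A\nabla\Psi=iD\Psi$. Then $A$ is symmetric, and for all entire functions $f$ and $g$, the functions $f(\Phi)+g(\Psi)$ and $-if(\Phi)+ig(\Psi)$ form a conjugate pair for $A$.

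(ii) Let $f_1$ and $f_2$ be holomorphic, and let $q$, $F$, $G$ and $g_2$ be smooth with $dq=F\,df_1+G\,dg_2$. Then $(f_1,G;f_2+F,g_2)$ satisfies (\ref{symm}).
\end{lemma}

\begin{proof}
In (i), $\nabla\Psi\cdot A\nabla\Phi=-i\nabla\Psi\cdot D\Phi=i\nabla\Phi\cdot D\Psi=\nabla\Phi\cdot A\nabla\Psi$, and the rest is the chain rule. In (ii), $df_1\wedge df_2=0$, while $d^2q=0$ says that $df_1\wedge dF=dG\wedge dg_2$.
\end{proof}

\section{Reduction to the failure of unique continuation from both ends}\label{reduct}

In this section we deduce Theorem \ref{main} from the following statement.

\begin{theorem}\label{two}
For each $\varepsilon>0$ there exist $L>0$, a continuous function $\gamma\colon\cyl\to\C$ and conjugate pairs $(a,\ta)$ and $(b,\tb)$ for $\gamma I$, of class $C^1(\cyl)$, such that
\begin{enumerate}
\item[(i)] $\sup|\gamma-1|<\varepsilon$, and $\gamma=1$ for $|x|\geq L$;
\item[(ii)] $a=\ta=0$ for $x\geq L$, and $b=\tb=0$ for $x\leq-L$;
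\item[(iii)] $b\ta-a\tb$ does not vanish identically.
\end{enumerate}
\end{theorem}

Fix such functions and write $\{u,v\}=\gamma(u\nabla v-v\nabla u)$. If $u\in C^1$ and $v\in W^{1,2}_{\rm loc}$ are solutions for $\gamma$, this field is divergence free, because for every test function $\varphi$
\[
\int\{u,v\}\cdot\nabla\varphi=\int\gamma\nabla v\cdot\nabla(u\varphi)-\int\gamma\nabla u\cdot\nabla(v\varphi)=0 .
\]
In particular $\{a,b\}=D\theta_0$ for some $\theta_0\in C^1(\cyl)$. By (ii), $\theta_0$ is constant on each end of $\cyl$, and so it is bounded. For small $s\in\C$ put
\begin{equation}\label{rho}
\rho_s=1+\frac{s\,(b\ta-a\tb)}{1+s\theta_0}.
\end{equation}
This $C^1$ function equals one for $|x|\geq L$ and tends uniformly to one as $s\to0$.

\begin{lemma}\label{moutard}
Let $s$ be so small that $1+s\theta_0$ and $\rho_s$ have no zeros. If $u\in W^{1,2}_{\rm loc}$ solves $\dv\gamma\nabla u=0$ in $\{|x|<L+1\}$, then there are $u_s,v_s\in W^{1,2}_{\rm loc}$ such that
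\begin{equation}\label{flux}
\rho_s^2\gamma\nabla u_s=\gamma\nabla u-Dv_s ,
\end{equation}
and such that $u_s=u$ and $v_s=0$ for $|x|>L$.
\end{lemma}

\begin{proof}
We may suppose that $s\neq0$. Let $\theta=s^{-1}+\theta_0$. For a solution $u$, define $p_u$ and $q_u$ by
\[
Dp_u=\{a,u\},\quad p_u=0\text{ for }x>L,\qquad Dq_u=\{b,u\},\quad q_u=0\text{ for }x<-L,
\]
and set
\[
Tu=u+\frac{aq_u-bp_u}{\theta}.
\]
Both products $aq_u$ and $bp_u$ vanish for $|x|>L$, so $Tu=u$ there. For the constant solution $1$ we have $p_1=-\ta$ and $q_1=-\tb$, and hence $T1=\rho_s$.

The identity $u\{a,b\}+a\{b,u\}-b\{a,u\}=0$ says that $u\nabla\theta+a\nabla q_u-b\nabla p_u=0$. Therefore
\[
\theta Tu=\theta u+q_ua-p_ub\qquad\text{and}\qquad\nabla(\theta Tu)=\theta\nabla u+q_u\nabla a-p_u\nabla b .
\]
In other words, the coefficients $\theta$, $q_u$ and $p_u$ may be treated as constants when $\theta Tu$ is differentiated. Put $r=p_1q_u-q_1p_u$. Expanding by bilinearity, we find
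\[
\begin{aligned}
\theta^2\{T1,Tu\}&=\{\theta T1,\theta Tu\}\\
&=\theta^2\{1,u\}+\theta\big(q_u\{1,a\}-p_u\{1,b\}+q_1\{a,u\}-p_1\{b,u\}\big)+r\{a,b\}\\
&=\theta^2\gamma\nabla u-\theta Dr+rD\theta .
\end{aligned}
\]
The product rule applies throughout, since each product has at most one factor which is merely in $W^{1,2}_{\rm loc}$, the others being $C^1$. As $\{T1,Tu\}=\rho_s^2\gamma\nabla(Tu/\rho_s)$, we obtain (\ref{flux}) with $u_s=Tu/\rho_s$ and $v_s=r/\theta$. Finally $r=0$ for $|x|>L$, because $p_1$ and $p_u$ vanish at one end and $q_1$ and $q_u$ at the other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{two}]
We may suppose that $\varepsilon<\min\re\gamma_*$. After a continuous modification of $\gamma_*$ by less than $\varepsilon/2$ on a compact subset of $B$, we may also suppose that $\gamma_*$ equals a constant $c$ on a disc $B'=\{|\zeta-\zeta_0|<R\}$ with closure in $B$. Apply Theorem \ref{two} with $\varepsilon/(4|c|)$ in place of $\varepsilon$. Identify $\{x<L+1\}$ with $B'\setminus\{\zeta_0\}$ by the conformal map $\zeta=\zeta_0+Re^{z-L-1}$, and define
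\[
\gamma_s=c\rho_s^2\gamma\ \text{ in }B',\qquad\gamma_s=\gamma_*\ \text{ elsewhere}.
\]
Then $\gamma_s=c$ near $\zeta_0$ and near $\partial B'$, so (i) and (ii) hold for small $s$. At a point where $b\ta-a\tb\ne0$, the map $s\mapsto\rho_s^2$ is injective near $s=0$ by (\ref{rho}). Thus the $\gamma_s$ are distinct.

Let $u$ solve (\ref{dirichlet}) for $\gamma_0$. Both the equation and the identity (\ref{flux}) are conformally invariant. Lemma \ref{moutard} therefore gives $u_s,v_s\in W^{1,2}(\Omega)$, with $u_s-u$ and $v_s$ compactly supported in $B'$, such that $\gamma_s\nabla u_s=\gamma_0\nabla u-cDv_s$ in $\Omega$. Consequently
\[
\int_\Omega\gamma_s\nabla u_s\cdot\nabla\varphi=\int_\Omega\gamma_0\nabla u\cdot\nabla\varphi\qquad\text{for all }\varphi\in W^{1,2}(\Omega).
\]
This shows both that $u_s$ solves (\ref{dirichlet}) for $\gamma_s$ with the same data $f$, and that $\Lambda_{\gamma_s}f=\Lambda_{\gamma_0}f$.
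\end{proof}

\section{Failure of unique continuation for symmetric matrix coefficients}\label{matrix}

We first prove Theorem \ref{two} with a matrix in place of $\gamma I$.

\begin{theorem}\label{aniso}
For each $\varepsilon>0$ there exist $L>0$, a continuous symmetric matrix $A$ on $\cyl$ and a map $W\in C^1(\cyl,\C^4)$, consisting of two conjugate pairs for $A$, such that
\begin{enumerate}
\item[(i)] $\sup|A-I|<\varepsilon$, and $A=I$ for $|x|\geq L$;
\item[(ii)] $a=\ta=0$ for $x\geq L$, and $b=\tb=0$ for $x\leq-L$;
\item[(iii)] near $x=0$ we have $A=I$ and $b\ta-a\tb\not\equiv0$;
\item[(iv)] on the open set $U=\{A\neq I\}$, the map $W$ is smooth and $\nabla a$ and $\nabla b$ are independent.
\end{enumerate}
\end{theorem}

The construction repeats two operations on thinner and thinner strips. Let $n$ be a sufficiently large integer, put $\ell=n^{-2}$, and let $k$, $k'$ and $\nu$ be integers with
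\[
n^4\leq k,k'\leq(n+1)^4,\qquad1\leq\nu\leq2n^4,\qquad\nu\notin\{k,k'\}.
\]
In the next two lemmata
\begin{equation}\label{modes}
f_1=c_1e^{-kz},\quad g_1=c_2e^{-k'\bar z},\quad f_2=c_3e^{\nu z},\quad g_2=c_4e^{\nu\bar z},\qquad c_j>0 .
\end{equation}
On a strip $S=\{x_0\leq x\leq x_0+\ell\}$ fix a smooth non-decreasing function $\xi(x)$, equal to zero near the left edge and to one near the right edge, with $|\xi'|\leq Cn^2$ and $|\xi''|\leq Cn^4$.

By a \emph{transition} on $S$ from $W_-$ to $W_+$ we mean a smooth symmetric matrix $A$ and a smooth map $W$, consisting of two conjugate pairs for $A$, with the following properties:
\begin{itemize}
\item $W=W_-$ near the left edge and $W=W_+$ near the right edge;
\item $|A-I|\leq C/n$;
\item $A=I$ near both edges and at every point where $\nabla a$ and $\nabla b$ are dependent.
\end{itemize}
By reflection, both lemmata remain true when the roles of the $f_j$ and the $g_j$ are interchanged. The first switches a small mode on or off.

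\begin{lemma}\label{switch}
Suppose that $|g_1|\leq e^{-n}|f_1|$ and $|f_2|\leq|g_2|$ on $S$. Then there are transitions in both directions between $(f_1,0;f_2,g_2)$ and $(f_1,g_1;f_2,g_2)$. They have the form $W=(f_1,G;f_2+F,g_2)$, where
\begin{equation}\label{FG}
|G|+|\nabla G|\leq Cn^{-1}|f_1|,\qquad|F|+|\nabla F|\leq Cn^{-1}|g_2|.
\end{equation}
\end{lemma}

\begin{proof}
Put $q=\nu\xi g_1g_2/(\nu-k')$. Since $df_1=-kf_1\,dz$ and $dg_2=\nu g_2\,d\bar z$, we have $dq=F\,df_1+G\,dg_2$ with
\[
G=\Big(\xi+\frac{\xi'}{2(\nu-k')}\Big)g_1,\qquad F=-\frac{\nu\,\xi'}{2k(\nu-k')}\,\frac{g_1}{f_1}\,g_2 .
\]
These have the required values near the edges. As $|\nu-k'|\geq1$, they satisfy (\ref{FG}), even with $n^6e^{-n}$ in place of $n^{-1}$. It follows that
\[
\frac{\nabla a}{-kf_1}=\nabla z+O(n^{-1}),\qquad\frac{\nabla b}{\nu g_2}=\nabla\bar z+\frac{f_2}{g_2}\nabla z+O(n^{-1}),
\]
and the same expansions hold with $D\ta$ and $D\tb$ in place of $\nabla a$ and $\nabla b$. Since $|f_2/g_2|\leq1$, the matrix with these two columns has a uniformly bounded inverse. So the matrix $A$ of Lemma \ref{recover} is defined and smooth on all of $S$, equals $I$ near the edges, and satisfies $|A-I|\leq C/n$. It is symmetric by Lemma \ref{recipes}(ii). For the opposite direction replace $\xi$ by $1-\xi$.
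\end{proof}

The second operation slows the decay of one mode so that it can overtake the other. The gradients may become dependent on the way, and the modulation in $t$ ensures that $A=I$ where this happens.

\begin{lemma}\label{shift}
If $0<h\leq40n^{-3}$, there is a transition on $S$ from $(f_1,g_1;f_2,g_2)$ to $(f_1,e^{k'h}g_1;f_2,e^{-\nu h}g_2)$. It is obtained by replacing $\bar z$ in (\ref{modes}) by
\[
\Psi=\bar z-h\xi(x)+ih\xi'(x)\frac{\sin mt}{m},\qquad m=k+k'+2\nu .
\]
\end{lemma}

\begin{proof}
The gradient of $\Psi$ and the exponentials $e^{-k'\Psi}$ and $e^{\nu\Psi}$ are single-valued on $\cyl$. We have
\begin{equation}\label{dpsi}
\Psi_x=1-h\xi'+ih\xi''\frac{\sin mt}{m},\qquad\Psi_t=-i(1-h\xi'\cos mt),
\end{equation}
so $|\nabla\Psi-\nabla\bar z|\leq C/n$. Let $A$ be the matrix of Lemma \ref{recipes}(i) with $\Phi=z$. Then $|A-I|\leq C/n$, and $A=I$ wherever $\nabla\Psi$ is a multiple of $\nabla\bar z$. Near the two edges $\Psi$ equals $\bar z$ and $\bar z-h$ respectively.

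It remains to examine the zeros of
\[
da\wedge db=\nu\big(k'c_2c_3e^{\nu z-k'\Psi}-kc_1c_4e^{\nu\Psi-kz}\big)\,dz\wedge d\Psi .
\]
At a zero, $\exp((k+\nu)z-(k'+\nu)\Psi)$ is a positive number, and so
\[
mt-\sigma\sin mt\in2\pi\Z,\qquad\text{where }\sigma=\frac{k'+\nu}{m}\,h\xi'(x)\in[0,1).
\]
The function $\tau\mapsto\tau-\sigma\sin\tau$ is strictly increasing and fixes each point of $2\pi\Z$. Hence $mt\in2\pi\Z$. By (\ref{dpsi}) we then have $\nabla\Psi=(1-h\xi')\nabla\bar z$, and so $A=I$ at this point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aniso}]
Fix a large integer $J$ and let $N=J^4$. Let $k_J$ and $\nu$ be the numbers $N$ and $N+1$, in either order. Put $k_n=n^4$ for $n>J$ and $d_n=20n^{-3}$ for $n\geq J$. We construct $A$ and $W$ for $x\geq0$, starting from
\[
A=I,\qquad W=(e^{-k_Jz},e^{-k_J\bar z};e^{\nu z},e^{\nu\bar z}).
\]
We say that stage $n$ has been reached at $x=x_n$ if, up to reflection, near this circle $A=I$ and $W=(f_1,0;f_2,g_2)$, where the functions are of the form (\ref{modes}) and
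\[
f_1=H_ne^{-k_n(z-x_n)},\qquad|f_2|=e^{-\nu d_n}|g_2| .
\]

To begin, apply Lemma \ref{shift} with $n=J$ and $h=d_J$. Afterwards $|f_1|=e^{-k_Jd_J}|g_1|\leq e^{-J}|g_1|$ and $|g_2|=e^{-\nu d_J}|f_2|$. The reflected form of Lemma \ref{switch} removes $f_1$, and we have reached stage $J$.

We pass from stage $n$ to stage $n+1$ through three consecutive strips of width $\ell=n^{-2}$. On the first, Lemma \ref{switch} introduces the mode
\[
g_1=e^{-n}H_ne^{-k_{n+1}(\bar z-x_n)},
\]
which satisfies $|g_1|\leq e^{-n}|f_1|$ there. On the second we apply Lemma \ref{shift} with $h=d_n+d_{n+1}$. Since $k_{n+1}-k_n\leq5n^3$ and $k_{n+1}h\geq20n$, the resulting modes satisfy, on the third strip,
\[
\Big|\frac{g_1}{f_1}\Big|\geq\exp\big(-n-3\ell(k_{n+1}-k_n)+k_{n+1}h\big)\geq e^{n},\qquad\Big|\frac{g_2}{f_2}\Big|=e^{-\nu d_{n+1}}.
\]
So the reflected form of Lemma \ref{switch} removes $f_1$, and stage $n+1$ is reached at $x_{n+1}=x_n+3n^{-2}$.

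The $x_n$ increase to a finite limit $x_\infty$, and $|A-I|\leq C/n$ between $x_n$ and $x_{n+1}$. Thus $A$ extends continuously by $I$ to $x\geq x_\infty$. Since $h\leq\ell$,
\[
H_{n+1}=H_n\exp\big(-n-k_{n+1}(3\ell-h)\big)\leq e^{-n}H_n .
\]
For the same reason $\re\Psi\geq x_n$ on the second strip. Together with (\ref{FG}) and (\ref{dpsi}), this shows that $a$, $\ta$ and their gradients are bounded by $Cn^4H_n$ between $x_n$ and $x_{n+1}$. Hence $a$ and $\ta$ extend by zero to $C^1$ functions.

The coefficients of $e^{\nu z}$ and $e^{\nu\bar z}$ in $b$ change only by the factors $e^{-\nu h}$. As $\sum d_n<\infty$, they have positive limits $c_3^\infty$ and $c_4^\infty$. The frequency $\nu$ is fixed, so by (\ref{FG}) and (\ref{dpsi}) the difference between $(b,\tb)$ and
\begin{equation}\label{limit}
\big(c_3^\infty e^{\nu z}+c_4^\infty e^{\nu\bar z},\ -ic_3^\infty e^{\nu z}+ic_4^\infty e^{\nu\bar z}\big)
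\end{equation}
tends uniformly to zero, together with its gradient, as $x\nearrow x_\infty$. We extend $(b,\tb)$ to $x\geq x_\infty$ by (\ref{limit}).

For $x\geq0$ use this construction with $k_J=N+1$ and $\nu=N$. For $x\leq0$ use it with $k_J=N$ and $\nu=N+1$, replacing $z$ by $-z$ and exchanging the two pairs. Near $x=0$ both halves give $A=I$ and
\[
W=(e^{-(N+1)z},e^{-(N+1)\bar z};e^{Nz},e^{N\bar z}),
\]
for which $b\ta-a\tb=-4e^{-x}\sin((2N+1)t)$. This proves (iii). Property (iv) holds by the definition of a transition, and (i) and (ii) hold once $J$ and $L$ are large.
\end{proof}

\section{Failure of unique continuation for scalar coefficients}\label{scalar}

We now remove the anisotropy. Fix the bounded open set $U$ of Theorem \ref{aniso}. Call $(A,W)$ \emph{admissible} if
\begin{itemize}
\item $A$ is continuous and symmetric on $\cyl$, and equals $I$ outside $U$;
\item $W\in C^1(\cyl,\C^4)$ consists of two conjugate pairs for $A$;
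\item on $U$ the map $W$ is smooth and $\nabla a$ and $\nabla b$ are independent.
\end{itemize}
In this case $A$ is smooth on $U$. The following lemma inserts oscillations in $x$ which, to leading order, do not disturb $W_t$. Means and primitives are taken in the variable $\tau\in\R/2\pi\Z$.

\begin{lemma}\label{oscillate}
Let $(A,W)$ be admissible with $|A-I|\leq\frac12$. Let $M(z,\tau)$ be a smooth symmetric matrix on $U\times\R/2\pi\Z$ with $|M-I|\leq\frac12$. Suppose that $\widehat M(z,\cdot)$ has mean $\widehat A(z)$, and that $M(z,\tau)=A(z)$ for $z$ outside a compact set $E\subset U$. Then for large $\lambda$ there is an admissible $(A_\lambda,W_\lambda)$, equal to $(A,W)$ outside $E$, such that uniformly on $E$
\[
A_\lambda(z)=M(z,\lambda x)+O(\lambda^{-1}),\qquad|\nabla W_\lambda-\nabla W|\leq C\sup|M-A|\,|\nabla W|+O(\lambda^{-1}).
\]
The constants in the $O$-terms may depend on $A$, $W$ and $M$.
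\end{lemma}

\begin{proof}
Let $V(z,\tau)\in\C^4$ be the vector of $x$-derivatives which (\ref{hat}) assigns to the $t$-derivatives $W_t(z)$ when the coefficients are $\widehat M(z,\tau)$. Then $V$ has mean $W_x$, and $|V-W_x|\leq C|M-A||W_t|$. Since $\alpha\neq0$, the map $(u_t,\tu_t)\mapsto(u_x,u_t)$ given by (\ref{hat}) is invertible, both for $A$ and for $M$. So the linear map with derivatives $V$ and $W_t$ has independent first and second gradients, and the matrix which Lemma \ref{recover} assigns to it is $M$. In particular $[V,W_t]=0$.

We will twice use the formula
\begin{equation}\label{solve}
[(0,0,c_1,c_2),dW]=c_1\,db-c_2\,da .
\end{equation}
Where $da$ and $db$ are independent, every one-form can be written uniquely in this way.

Let $w^0(z,\tau)$ be the primitive of $V-W_x$ with mean zero. Then $[w^0,W_t]=0$. By (\ref{solve}) there is a unique $w^1(z)$, with its first two components zero, such that $[w^1,W_t]=0$ and $[w^1,W_x]$ is the mean of $-\frac12[w^0,w^0_\tau]$. Put $w=w^0+w^1$. Then $[w,W_t]=0$, and $[w,W_x]+\frac12[w,w_\tau]$ has mean zero. Let $K(z,\tau)$ be the primitive of this last function with mean zero. Both $w$ and $K$ are smooth and vanish for $z\notin E$.

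Set $y=\lambda^{-1}w(z,\lambda x)$ and $W^\sharp=W+y$, so that
\begin{equation}\label{sharp}
W^\sharp_x=V(z,\lambda x)+O(\lambda^{-1}),\qquad W^\sharp_t=W_t+O(\lambda^{-1}).
\end{equation}
The matrix belonging to $W^\sharp$ need not be symmetric. To correct this, consider the one-form
\[
\kappa=[y,dW]+\tfrac12[y,dy]-d\big(\lambda^{-2}K(z,\lambda x)\big).
\]
As $[W_x,W_t]=0$, we have $d\kappa=[W^\sharp_x,W^\sharp_t]\,dx\wedge dt$. By the choice of $w$ and $K$, the terms of order $\lambda^{-1}$ in $\kappa$ cancel, and
\[
\kappa=\lambda^{-2}\big(\tfrac12[w,d'w]-d'K\big)(z,\lambda x),
\]
where $d'$ is the differential in $(x,t)$ at fixed $\tau$. Thus $\kappa=O(\lambda^{-2})$ and $\nabla\kappa=O(\lambda^{-1})$.

By (\ref{sharp}) and compactness, for large $\lambda$ the matrix $(\nabla a^\sharp,\nabla b^\sharp)$ has a bounded inverse on $E$, and the gradient of this inverse is $O(\lambda)$. So (\ref{solve}), applied to $W^\sharp$, gives a smooth $c=(0,0,c_1,c_2)$ supported in $E$ with
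\[
[c,dW^\sharp]=-\kappa,\qquad\nabla c=O(\lambda^{-1}).
\]
Put $W_\lambda=W^\sharp+c$. Since $[c_x,c_t]=0$,
\[
[\partial_xW_\lambda,\partial_tW_\lambda]\,dx\wedge dt=d\kappa+d[c,dW^\sharp]=0 .
\]
Also (\ref{sharp}) remains true for $W_\lambda$. Lemma \ref{recover} now provides a smooth symmetric matrix $A_\lambda$ on $U$, equal to $A$ outside $E$, and both estimates follow from (\ref{sharp}).
\end{proof}

The lemma holds equally in the coordinates $(x+t)/\sqrt2$ and $(t-x)/\sqrt2$, because $D$ commutes with rotations. In that case we take $\lambda\in\sqrt2\,\Z$, so that the oscillations are defined on $\cyl$. The same remark applies to the next lemma.

\begin{lemma}\label{equalise}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $(A,W)$ be admissible with $|A-I|\leq\varepsilon_0$ and $|a_{11}-a_{22}|\leq\mu\leq\varepsilon_0$, and let $0<\eta\leq\mu$. Then there is an admissible $(A',W')$, equal to $(A,W)$ outside $U$, such that
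\[
|a'_{11}-a'_{22}|\leq\eta,\qquad|a'_{12}|\leq2|a_{12}|+\eta,
\]
\[
|A'-A|\leq C\sqrt\mu,\qquad|\nabla W'-\nabla W|\leq C\sqrt\mu\,(1+|\nabla W|).
\]
\end{lemma}

\begin{proof}
The set $\{|a_{11}-a_{22}|\geq\eta/4\}$ is a compact subset of $U$. Choose $\chi,\chi_1\in C_0^\infty(U)$ with values in $[0,1]$, such that $\chi=1$ on this set and $\chi_1=1$ on the support of $\chi$. Let $\widehat A=(\alpha,\beta,\delta)$, and put
\[
e=\alpha\delta+\beta^2-1=\frac{a_{22}-a_{11}}{a_{11}},\qquad g=1-\Big(\frac{\alpha\delta}{\alpha\delta-\chi e}\Big)^{1/2},
\]
with the principal square root. Then $g\in C_0^\infty(U)$ and $|g|\leq C\mu$. The functions $s_1=\sqrt\mu\,\chi_1$ and $s_2=g/\sqrt\mu$ are bounded by $C\sqrt\mu$, and $s_1s_2=g$. Let
\[
\phi(z,\tau)=\frac{1+s_1\exp(i\tau)}{1+s_2\exp(-i\tau)} .
\]
Expansion in geometric series shows that $\phi$ and $1/\phi$ both have mean $1-g$. So the matrix $M=(m_{ij})$ defined by
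\[
\widehat M=\Big(\frac{\alpha\phi}{1-g},\ \beta,\ \frac{\delta}{(1-g)\phi}\Big)
\]
satisfies $|M-A|\leq C\sqrt\mu$ and the hypotheses of Lemma \ref{oscillate}. Moreover
\[
\frac{m_{22}}{m_{11}}=\frac{\alpha\delta}{(1-g)^2}+\beta^2=1+(1-\chi)e,\qquad\frac{m_{12}}{m_{11}}=\frac{a_{12}}{a_{11}} .
\]
Since $|m_{11}|\leq2|a_{11}|$, we get $|m_{11}-m_{22}|\leq\eta/2$ and $|m_{12}|\leq2|a_{12}|$. Now apply Lemma \ref{oscillate} with $\lambda$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Measure the anisotropy of a symmetric matrix by
\[
\mathcal N(A)=|a_{11}-a_{22}|+2|a_{12}|.
\]
A rotation of the coordinates through $\pi/4$ interchanges the two terms. Suppose that $(A,W)$ is admissible and $\mathcal N(A)\leq\mu$, where $|A-I|$ and $\mu$ are small. Apply Lemma \ref{equalise} with $\eta=\mu/20$. In the rotated coordinates the new matrix has $|a_{11}-a_{22}|\leq4\mu$ and $2|a_{12}|\leq\eta$. Apply the lemma again in those coordinates, with $4\mu$ in place of $\mu$ and the same $\eta$. The result satisfies $\mathcal N\leq5\eta=\mu/4$.

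Take $(A_0,W_0)$ from Theorem \ref{aniso} with $|A_0-I|\leq\mu_0/4$, where $\mu_0>0$ is small, and repeat this double step. With $\mu_j=4^{-j}\mu_0$, we obtain admissible $(A_j,W_j)$, equal to $(A_0,W_0)$ outside $U$, such that $\mathcal N(A_j)\leq\mu_j$ and
\[
|A_{j+1}-A_j|\leq C\sqrt{\mu_j},\qquad|\nabla W_{j+1}-\nabla W_j|\leq C\sqrt{\mu_j}\,(1+|\nabla W_j|).
\]
Since $\sum\sqrt{\mu_j}=2\sqrt{\mu_0}$, all the matrices stay within $C\sqrt{\mu_0}$ of $I$. So Lemma \ref{equalise} applies at every step if $\mu_0$ is small enough.

The $A_j$ converge uniformly to a continuous matrix with $\mathcal N=0$, that is, to $\gamma I$ for a continuous $\gamma$ with $|\gamma-1|\leq C\sqrt{\mu_0}$. The last displayed inequality shows first that the $\nabla W_j$ are uniformly bounded on $U$, and then that they converge uniformly. As $W_j=W_0$ outside the bounded set $U$, the $W_j$ converge in $C^1$, and the limit consists of two conjugate pairs for $\gamma I$. Nothing has been changed near $x=0$ or for $|x|\geq L$. So (i), (ii) and (iii) follow from Theorem \ref{aniso} when $C\sqrt{\mu_0}<\varepsilon$.
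\end{proof}

By Section \ref{reduct}, this completes the proof of Theorem \ref{main}.

\appendix
\section*{Appendix: Failure of Runge Approximation}

The conductivity $\gamma_0$ of Section \ref{reduct} is constant near $\zeta_0$. We show that some harmonic polynomial cannot be approximated there by solutions in $\Omega$.

Put $\nu=N+1$, with $N$ as in Section \ref{matrix}. By (\ref{limit}), applied to the left half of the cylinder, $a=c'e^{-\nu z}+c''e^{-\nu\bar z}$ for $x\leq-L$, where $c',c''>0$. A solution $u$ for $\gamma_0$ in $\Omega$ is harmonic near $\zeta_0$, so for $x<-L$ it has an expansion
\[
u=u^{(0)}+\sum_{j\geq1}\big(u^{(j)}e^{jz}+u^{(-j)}e^{j\bar z}\big).
\]
The field $\{a,u\}$ is divergence free and vanishes for $x>L$. Its flux through a circle in $\{x<-L\}$ is therefore zero:
\[
0=\int_0^{2\pi}(au_x-ua_x)\,dt=4\pi\nu\big(c'u^{(\nu)}+c''u^{(-\nu)}\big).
\]
This relation between Taylor coefficients survives $L^2$ convergence on any disc about $\zeta_0$, and $(\zeta-\zeta_0)^\nu$ does not satisfy it.

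\begin{thebibliography}{99}

\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr., \emph{Convex integration and the $L^p$ theory of elliptic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008).

\bibitem{AP} K. Astala and L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. 163 (2006).

\bibitem{AN} C. Athorne and J.J.C. Nimmo, \emph{On the Moutard transformation for integrable partial differential equations}, Inverse Problems 7 (1991).

\bibitem{BU} R.M. Brown and G. Uhlmann, \emph{Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions}, Comm. Partial Differential Equations 22 (1997).

\bibitem{B} A.L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. 16 (2008).

\bibitem{C} A.P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Rio de Janeiro, 1980.

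\bibitem{DKN} T. Daud\'e, N. Kamran and F. Nicoleau, \emph{On nonuniqueness for the anisotropic Calder\'on problem with partial data}, Forum Math. Sigma 8 (2020).

\bibitem{F} E. Francini, \emph{Recovering a complex coefficient in a planar domain from the Dirichlet-to-Neumann map}, Inverse Problems 16 (2000).

\bibitem{GN} P.G. Grinevich and R.G. Novikov, \emph{Moutard transforms for the conductivity equation}, Lett. Math. Phys. 109 (2019).

\bibitem{IVV} T. Iwaniec, G.C. Verchota and A.L. Vogel, \emph{The failure of rank-one connections}, Arch. Ration. Mech. Anal. 163 (2002).

\bibitem{KR} C.E. Kenig and D.J. Rule, \emph{The regularity and Neumann problem for non-symmetric elliptic operators}, Trans. Amer. Math. Soc. 361 (2009); arXiv:math/0610766.

\bibitem{LTV} E. Lakshtanov, J. Tejero and B. Vainberg, \emph{Uniqueness in the inverse conductivity problem for complex-valued Lipschitz conductivities in the plane}, SIAM J. Math. Anal. 49 (2017).

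\bibitem{Me} V.Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR-Sb. 72 (1992).

\bibitem{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974).

\bibitem{Mil} G.W. Milton, \emph{The Theory of Composites}, Cambridge University Press, 2002.

\bibitem{Na} A.I. Nachman, \emph{Global uniqueness for a two-dimensional inverse boundary value problem}, Ann. of Math. 143 (1996).

\bibitem{N} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

\bibitem{P} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963).

\end{thebibliography}

\end{document}
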